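\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts,hyperref}

\title[Torsion in the middle homology]{Torsion in the middle homology of congruence hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\swapnumbers
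\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{subsection}

\begin{document}

\begin{abstract}
In which degree does the torsion homology of an arithmetic group grow? For the principal congruence subgroups of a cocompact lattice of simplest type in $\SO_{2n+1,1}$, and any strongly acyclic coefficients, we show that $H_n$ alone grows at least at the rate conjectured by Bergeron and Venkatesh. The reason is that its order is an integer multiple of the Reidemeister torsion.
\end{abstract}
\maketitle
\tableofcontents

\section{Torsion in the middle degree}

Analytic torsion computes an alternating product of the orders of homology groups. It can therefore show that the homology of a manifold has a great deal of torsion, but it does not say in which degree this torsion lies. In this paper we locate the degree for congruence hyperbolic manifolds defined by quadratic forms, in every odd dimension.

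\subsection{} \label{bv}
Let $\G$ be a semisimple anisotropic $\Q$-group, $K$ a maximal compact subgroup of $G=\G(\R)$, and $\Gamma\subset \G(\Q)$ an arithmetic lattice. Suppose that $\rank(G)-\rank(K)=1$. Then $G/K$ has odd dimension $2n+1$. Let $\Gamma_N\leqslant\Gamma$ be subgroups of finite index such that the injectivity radius of $\Gamma_N\backslash G/K$ tends to infinity.

An \emph{integral} $\Gamma$-module is a free $\Z$-module $M$ of finite rank on which $\Gamma$ acts. It is \emph{arithmetic} if the action on $M\otimes\Q$ comes from an algebraic representation of $\G$. An arithmetic module is \emph{strongly acyclic} if the Laplacians on $M\otimes\C$-valued forms on $\Gamma_N\backslash G/K$ are bounded below by a positive constant, independent of $N$ and of the degree. Such modules always exist \cite[\S 8.1]{BV}, and their homology is finite. For them, Bergeron and Venkatesh proved that
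\begin{equation}\label{limit}
\lim_N\ \sum_j(-1)^{j-n}\,\frac{\log|H_j(\Gamma_N,M)|}{[\Gamma:\Gamma_N]}=c_{G,M}\,\vol(\Gamma\backslash G/K),
\end{equation}
with an explicit constant $c_{G,M}>0$; see \cite[(1.4.2), Theorem 4.5 and Proposition 5.2]{BV}.

Their main theorem \cite[Theorem 1.4]{BV} is obtained by discarding the negative terms. It bounds from below the \emph{sum} of the contributions of all degrees $j\equiv n \pmod 2$. They conjecture that, for congruence subgroups, the degree $j=n$ accounts for the whole limit \cite[Conjecture 1.3]{BV}.

\subsection{} \label{setup}
We consider the cocompact arithmetic hyperbolic lattices of simplest type. Let $F\subset\R$ be a totally real number field with ring of integers $\mathfrak{o}$. Let $(V,q)$ be an anisotropic quadratic space over $F$, of signature $(d,1)$ at the given real place and positive definite at the others, with $d\geq 3$. Write $q(v)=\langle v,v\rangle$, and fix an $\mathfrak{o}$-lattice $\Lambda\subset V$ with $\langle\Lambda,\Lambda\rangle\subset\mathfrak{o}$. Put $\G=\mathrm{Res}_{F/\Q}\SO(q)$. The symmetric space is $\Hy^d$, which we realize as one sheet of the hyperboloid $q=-1$ in $V\otimes_F\R$.

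Let $\Gamma(1)\subset \G(\Q)$ be the stabilizer of $\Lambda$ and of this sheet. For a nonzero ideal $\fa\subset\mathfrak{o}$, let $\Gamma(\fa)$ be the kernel of its action on $\Lambda/\fa\Lambda$. Lemma \ref{separation} below provides a constant $N_0$, depending only on $\Lambda$ and $q$. We call a finite index subgroup of $\Gamma(1)$ \emph{deep} if it is contained in $\Gamma(\fa)$ for some $\fa$ of norm greater than $N_0$. Thus all but finitely many principal congruence subgroups are deep, and so are all their subgroups of finite index.

\begin{thm}\label{main}
Suppose that $d=2n+1$. Let $\Gamma\leqslant\Gamma(1)$ be of finite index, and let $\Gamma_N\leqslant\Gamma$ be deep subgroups such that the injectivity radius of $\Gamma_N\backslash\Hy^d$ tends to infinity. Then, for every strongly acyclic arithmetic $\Gamma$-module $M$,
\begin{equation}\label{lower}
\liminf_N\ \frac{\log|H_n(\Gamma_N,M)|}{[\Gamma:\Gamma_N]}\ \geq\ c_{G,M}\,\vol(\Gamma\backslash\Hy^d)\ >\ 0 .
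\end{equation}
In particular \eqref{lower} holds for $\Gamma_N=\Gamma\cap\Gamma(\fa_N)$, where the $\fa_N$ are any ideals whose norms tend to infinity.
\end{thm}

For these groups, then, the sum in \cite[Theorem 1.4]{BV} may be replaced by its middle term, with no loss in the constant and no further condition on $M$. This is the lower bound predicted by the conjecture.

\medskip
\noindent
{\em Example.} Take $F=\Q(\sqrt2)$ and $q=x_1^2+\dots+x_7^2-\sqrt2\,x_8^2$. Let $M$ be a stable lattice in the tensor induction of $\wedge^4V$ from $F$ to $\Q$. At the noncompact place its highest weights are $(1,1,1,\pm1)$, so it is strongly acyclic by \cite[Lemma 4.1]{BV}. The theorem of Bergeron and Venkatesh shows that $|H_1|\cdot|H_3|\cdot|H_5|$ grows exponentially along principal congruence subgroups. Theorem \ref{main} shows that $|H_3|$ does.

\medskip

We deduce Theorem \ref{main} from an exact statement about a single manifold, in which the coefficients need not be arithmetic. For an integral module $L$ whose homology is finite in degrees $\leq k$, put
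$$E_k(\Gamma,L)=\frac{|H_k(\Gamma,L)|\cdot|H_{k-2}(\Gamma,L)|\cdots}{|H_{k-1}(\Gamma,L)|\cdot|H_{k-3}(\Gamma,L)|\cdots}\ \in\ \Q_{>0}.$$
We write $L^*$ for the dual module.

\begin{thm}\label{divisibility}
Let $\Gamma$ be a deep subgroup of $\Gamma(1)$, and let $L$ be an integral $\Gamma$-module.
\begin{enumerate}
\item If $2k\leq d$ and $H_j(\Gamma,L)$ is finite for $j\leq k$, then $E_k(\Gamma,L)$ is an integer.
\item If $d=2n+1$ and all the $H_j(\Gamma,L)$ are finite, then
\begin{equation}\label{multiple}
|H_n(\Gamma,L)|=E_{n-1}(\Gamma,L)\cdot E_{n-1}(\Gamma,L^*)\cdot\prod_j|H_j(\Gamma,L)|^{(-1)^{j-n}}.
\end{equation}
In particular, $|H_n(\Gamma,L)|$ is a positive integer multiple of the alternating product.
\end{enumerate}
\end{thm}

The alternating product is, up to inversion, the Reidemeister torsion of $L\otimes \R$, and hence its analytic torsion \cite{Muller}.

\medskip
\noindent
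{\em Remark.} Since \eqref{multiple} holds for each group separately, \eqref{lower} holds for any sequence of deep subgroups that satisfies \eqref{limit}. By \cite{ABB}, Benjamini--Schramm convergence to $\Hy^d$ is enough for this.

\medskip

We do \emph{not} prove the matching upper bound, and so we fall short of the full conjecture even for these groups. Nor do we treat other lattices of fundamental rank one. We return to this in \S \ref{questions}.

\subsection{}
For $d=3$ the exact limit is found in \cite{BV}. For $d=5$, the inequality \eqref{lower} follows from \eqref{limit} once $H_0$ and $H_4$ are bounded, as in \cite[\S 8.6]{BV}. For $d\geq7$ we know of no published result that isolates a single degree along congruence subgroups.

The analytic method has been extended to Benjamini--Schramm convergent sequences \cite{ABB}, to varying coefficients \cite{MP}, and to noncompact quotients (see \cite{Berland} and its references). In each case it controls an alternating sum. Individual degrees have been shown to be negligible in higher rank: below the rational rank by Abert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG}, and in degree one by Slutsky \cite{Slutsky}. These results do not apply to hyperbolic manifolds.

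\subsection{} \label{method}
Our method does not bound the homology outside the middle degree at all. It shows that this homology enters \eqref{limit} with a definite sign.

Fix a prime $p$. We deform a multiple $L^{\oplus m}$ of the local system $L$ by inserting a matrix of variables along each of finitely many totally geodesic hypersurfaces. For a suitable choice of matrices, the homology below the middle degree vanishes outside a subset of codimension two in the parameter space. The $p$-part of $E_k^m$ is then given by a value of a rational function which has no polar divisor. Such a function is regular, so its value is $p$-integral.

The argument rests on a substantial result from elsewhere: {\em J.~G.~Chen's recent proof \cite{Chen} of the Singer conjecture modulo $p$ for hyperbolic manifolds with virtually RFRS fundamental group.} We use it together with an approximation theorem of Jaikin-Zapirain \cite{JZ}. Both are stated in \S \ref{generic}.

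Several other ideas are borrowed.
\begin{itemize}
\item[--] Proposition \ref{integrality} is a form of the structure theorem of Buchsbaum and Eisenbud \cite{BE}, and is akin to the positivity of partial Euler characteristics \cite{Serre}.
\item[--] The constructions of \S \ref{artin} adapt those of Bergeron, Haglund and Wise \cite{BHW,HW} and of Agol \cite{Agol}.
\item[--] The deformation is a kind of bending \cite{JM}.
\item[--] Cutting along hypersurfaces is used to prove vanishing theorems of Singer type in \cite{OS,AOS}. The nearest relative of our Proposition \ref{pseudonull} seems to be the twisted Singer theorem for these manifolds \cite[Theorem 5.1]{ChenTwisted}.
\end{itemize}

\subsection{Organization of the paper.}
\S \ref{algebra} contains the commutative algebra, and two simple examples that illustrate it.

In \S \ref{artin} we choose the hypersurfaces, embed $\Gamma(\fa)$ in a right-angled Artin group, and construct a sequence of monomial representations of that group.

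\S \ref{generic} shows that twisting by these representations kills the homology modulo $p$ below the middle degree.

In \S \ref{deform} we join them to the trivial representation, and prove Theorems \ref{main} and \ref{divisibility}.

Finally, \S \ref{questions} describes what remains open.

\section{Determinants and partial Euler characteristics} \label{algebra}

\subsection{} \label{det}
We recall the determinant of a complex; see \cite[Appendix A]{GKZ}. Let
$$B:\quad 0\to B_{k+1}\to B_k\to\dots\to B_0\to0$$
be a complex of finite dimensional vector spaces with bases $\beta_j$. It is exact if and only if there are partitions $\beta_j=\beta_j'\sqcup\beta_j''$, with $\beta_0'$ and $\beta_{k+1}''$ empty, such that for $0\leq j\leq k$ the block of the differential going from $\beta_{j+1}'$ to $\beta_j''$ is square and has nonzero determinant $\mu_j$. In that case
\begin{equation}\label{tau}
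\tau(B)=\prod_{j=0}^k\mu_j^{(-1)^{k-j}}
\end{equation}
is independent, up to sign, of the partitions.

Suppose that $B$ and its bases come from a complex $B^\circ$ of free modules over a discrete valuation ring, with normalized valuation $v$. Then
\begin{equation}\label{valuation}
v(\tau(B))=\sum_{j=0}^k(-1)^{k-j}\length H_j(B^\circ).
\end{equation}
Indeed, a change of bases of $B^\circ$ multiplies $\tau$ by a unit. In suitable bases $B^\circ$ is a direct sum of complexes with two terms of rank one, and for these the formula is clear.

We call a module over a Noetherian domain \emph{pseudo-null} if its localization at every prime of height $\leq1$ is zero.

\begin{prop}\label{integrality}
Let $R$ be a Noetherian unique factorization domain, $\cO$ a discrete valuation ring, and $\epsilon:R\to\cO$ a ring homomorphism. Let $C$ be a complex of finite free $R$-modules in degrees $\geq0$, and put $\overline C=C\otimes_R\cO$. Suppose that $H_j(C)$ is pseudo-null for $j<k$, and that $H_j(\overline C)$ has finite length for $j\leq k$. Then
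$$\sum_{j=0}^k(-1)^{k-j}\length H_j(\overline C)\geq0 .$$
\end{prop}

\begin{proof}
Fix bases of the $C_j$. The image of $\overline C_{k+1}\to\overline C_k$ is a free $\cO$-module, generated by the images of the basis vectors. By Nakayama's lemma, some of these images form a basis of it. Let $B_{k+1}\subset C_{k+1}$ be spanned by the corresponding basis vectors, and put $B_j=C_j$ for $j\leq k$. This defines a subcomplex $B$ in degrees $0,\dots,k+1$. Writing $\overline B=B\otimes_R\cO$, we have
$$H_j(B)=H_j(C)\quad(j<k),\qquad H_j(\overline B)=H_j(\overline C)\quad(j\leq k),\qquad H_{k+1}(\overline B)=0 .$$

In particular $\overline B$ is exact over the fraction field of $\cO$. Choose partitions for it as in \S \ref{det}, and let $\mu_j\in R$ be the corresponding minors of $B$. Since $\epsilon(\mu_j)\neq0$, the $\mu_j$ are nonzero. So $B$ is exact over the fraction field of $R$, and its determinant $\tau$ is given by \eqref{tau}.

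Let $\fq$ be a prime of height one. By \eqref{valuation} over $R_\fq$ and the hypothesis on $C$,
$$v_\fq(\tau)=\length H_k(B)_\fq\geq0 .$$
As this holds for every $\fq$, we have $\tau\in R$. Clear denominators in \eqref{tau} and apply $\epsilon$. This shows that the determinant of $\overline B$ is $\epsilon(\tau)$, which lies in $\cO$. The assertion now follows from \eqref{valuation} over $\cO$.
\end{proof}

\subsection{}
Two examples show the role of codimension. Let $L$ be a local system of free $\Z$-modules on the circle, with monodromy $T$, and suppose that $D=|\det(1-T)|>1$. Then $|H_0|=D$ and $H_1=0$, so that $E_1=1/D$ is not an integer. If we deform the monodromy to $tT$, then $H_0$ is supported on the divisor $\det(1-tT)=0$, and the Proposition does not apply.

Now pull $L$ back to the two-dimensional torus, and deform the two monodromies to $t_1T$ and $t_2$. Then $H_0$ is killed by the coprime polynomials $\det(1-t_1T)$ and $1-t_2$, so it is pseudo-null. The Proposition predicts that $E_1$ is an integer, and indeed $|H_0|=|H_1|=D$.

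\section{Hypersurfaces and a right-angled Artin group} \label{artin}

We keep the notation of \S \ref{setup}. The material of this section is close to \cite{BHW,HW,Agol}. We give proofs, because we need to keep track of the hypersurfaces and to allow every ideal of large norm.

\subsection{}
A hyperplane of $\Hy^d$ has the form $v^\perp$ with $q(v)>0$. We call it \emph{rational} if $v$ can be taken in $\Lambda$. Rational hyperplanes are dense among all hyperplanes. Two distinct hyperplanes $v^\perp,w^\perp$ meet if and only if $\langle v,w\rangle^2<q(v)q(w)$. If they do not meet, their distance $r$ satisfies $\langle v,w\rangle^2=q(v)q(w)\cosh^2r$.

\begin{lem}\label{filling}
There is a finite union $\cH$ of $\Gamma(1)$-orbits of rational hyperplanes with the following property. If $P$ is any hyperplane and $x$ is a point at distance $1$ from $P$, then $P$ and $x$ lie in different components of $\Hy^d-H$ for some $H\in\cH$.
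\end{lem}

\begin{proof}
The pairs $(P,x)$ are parametrized by the unit tangent bundle of $\Hy^d$, on which $\Gamma(1)$ acts cocompactly. Consider the condition on $(P,x,H)$ that $H$ separates $P$ from $x$ and is at positive distance from both. This condition is open. It holds when $H$ is the perpendicular bisector of the shortest segment from $x$ to $P$. So every pair has a neighbourhood on which a single rational hyperplane will do, and we conclude by compactness.
\end{proof}

Fix such an $\cH$, and write $\cH=\{v^\perp:v\in\cV\}$, where $\cV\subset\Lambda$ is a finite union of $\Gamma(1)$-orbits. The form $q$ takes finitely many values on $\cV$. Hence the $v\in\cV$ for which $v^\perp$ meets a given compact set are bounded at every real place, and are finite in number. That is, $\cH$ is locally finite.

\begin{lem}\label{separation}
There is a constant $N_0$ such that, if $\fa$ has norm greater than $N_0$, then $\Gamma(\fa)$ is torsion-free and the following hold for all $H,H'\in\cH$ and $\gamma\in\Gamma(\fa)$.
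\begin{enumerate}
\item If $\dist(H,\gamma H)\leq1$, then $\gamma$ preserves $H$ and each of its two sides.
\item If $H$ and $H'$ are disjoint and $\dist(H,H')\leq1$, then $H$ and $\gamma H'$ are disjoint.
\end{enumerate}
Moreover, the injectivity radius of $\Gamma(\fa)\backslash\Hy^d$ tends to infinity with the norm of $\fa$.
\end{lem}

\begin{proof}
For each $r$, the elements of $\Gamma(1)$ that move some point by at most $r$ form finitely many conjugacy classes. The subgroups $\Gamma(\fa)$ are normal, and an element $\gamma\neq1$ lies in $\Gamma(\fa)$ for only finitely many $\fa$. This proves the assertions about torsion and the injectivity radius.

Let $v,w\in\cV$ and $\gamma\in\Gamma(\fa)$, and suppose that both $w^\perp$ and $\gamma w^\perp$ are within distance $1$ of $v^\perp$. The number $\langle v,\gamma w-w\rangle$ belongs to $\fa$. At the given real place its absolute value is at most $2\cosh(1)\sqrt{q(v)q(w)}$. At the other places it is bounded by the Cauchy--Schwarz inequality. Its norm is therefore bounded in terms of $\cV$ alone. If $N_0$ exceeds this bound, then
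\begin{equation}\label{sameproduct}
\langle v,\gamma w\rangle=\langle v,w\rangle .
\end{equation}

For (1), write $H=v^\perp$ and take $w=v$. Then \eqref{sameproduct} gives $q(\gamma v-v)=0$. Since $q$ is anisotropic, $\gamma v=v$.

For (2), write $H=v^\perp$ and $H'=w^\perp$, and suppose that $\gamma H'$ meets $H$. We have $\gamma H'\neq H$, since otherwise (1) would give $H'=H$. So $\langle v,\gamma w\rangle^2<q(v)q(w)$. By \eqref{sameproduct}, $H'$ meets $H$, a contradiction.
\end{proof}

\subsection{} \label{iota}
From here until \S \ref{proofs}, we fix $\fa$ of norm greater than $N_0$ and put
$$\Gamma=\Gamma(\fa),\qquad X=\Gamma\backslash\Hy^d .$$
By local finiteness and Lemma \ref{separation}(1), the images in $X$ of the members of $\cH$ form a finite set $\cS$ of closed, embedded, two-sided, totally geodesic hypersurfaces. We choose a coorientation of each.

Let $A$ be the right-angled Artin group defined as follows. It has one generator $a_\Sigma$ for each $\Sigma\in\cS$. Two distinct generators $a_\Sigma,a_{\Sigma'}$ are called \emph{adjacent} if $\Sigma$ meets $\Sigma'$, and the relations say that adjacent generators commute.

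Choose a base point of $X$ on none of the hypersurfaces. A loop in general position spells a word: we record $a_\Sigma^{\pm1}$ each time it crosses $\Sigma$, the sign being given by the coorientation. This defines a homomorphism
$$\iota:\Gamma=\pi_1(X)\longrightarrow A .$$
To see that the word is invariant under homotopy, it suffices to check that a small loop around a stratum of codimension two spells the identity. Such a loop crosses each hypersurface containing the stratum twice, with opposite signs, and the corresponding generators commute.

A loop in $X-\Sigma$ does not cross $\Sigma$, and a loop in $\Sigma$ can be pushed off to one side. Hence, if $Z$ is either $\Sigma$ or a component of $X-\Sigma$,
\begin{equation}\label{omit}
\iota(\pi_1Z)\ \text{ is conjugate into }\ \langle a_{\Sigma'}:\Sigma'\neq\Sigma\rangle .
\end{equation}

We say that a word is \emph{separated} if, between any two occurrences of a generator $a$ (with either exponent), there occurs a generator which is neither equal nor adjacent to $a$.

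\begin{lem}\label{word}
If $\gamma\in\Gamma$ is nontrivial, then some power of $\iota(\gamma)$ is represented by a nonempty separated word.
\end{lem}

\begin{proof}
Let $x_0\in\Hy^d$ lift the base point. Passing to a power of $\gamma$, we may suppose that $\dist(x_0,\gamma x_0)>1$. Take a geodesic segment from $x_0$ to a generic point very close to $\gamma x_0$. It crosses the members of $\cH$ one at a time, and the word it spells represents $\iota(\gamma)$. This word is nonempty, by Lemma \ref{filling} applied to the hyperplane perpendicular to the segment at $x_0$.

Suppose that the segment crosses $H$ and later $H_1$, and that both have image $\Sigma$. A geodesic crosses a hyperplane at most once, so $H_1\neq H$. By Lemma \ref{separation}(1), $\dist(H,H_1)>1$. Between the two crossings there is therefore a point $x$ at distance exactly $1$ from $H$. By Lemma \ref{filling}, some $H'\in\cH$ separates $x$ from $H$. The segment crosses $H'$ between $H$ and $H_1$. Also $H'$ is disjoint from $H$ and within distance $1$ of it. By Lemma \ref{separation}(2), the image of $H'$ is disjoint from $\Sigma$, as required.
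\end{proof}

\subsection{Walls.} \label{walls}
Let $W$ be the presentation complex of $A$. It has one vertex, an oriented edge for each generator, and a square for each adjacent pair. In a finite cover of $W$, a \emph{wall} is a class of edges under the equivalence relation generated by ``being opposite sides of a square''. The edges of a wall all carry the same label $a$, and the initial points of any two of them are joined by a path whose labels are adjacent to $a$. The indicator function of a wall is a $1$-cocycle.

We define finite index subgroups $A=A_0\geqslant A_1\geqslant\cdots$ inductively. Let $W_i$ be the connected cover that corresponds to $A_i$, and $\cW_i$ its set of walls. The cocycles just described give a homomorphism
$$\psi_i:A_i\longrightarrow\Z^{\cW_i}.$$
Put
$$K_i=\ker\psi_i,\qquad A_{i+1}=\ker(\psi_i\bmod 2),\qquad Q_i=A/K_i .$$
Deck transformations permute the walls, so by induction $A_i$ and $K_i$ are normal in $A$.

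The preimage in $W_{i+1}$ of a wall of $W_i$ is a union of walls. Hence
\begin{equation}\label{chain}
K_{i+1}\subset K_i\subset A_{i+1}.
\end{equation}
It follows that $K_i/K_{i+1}$ embeds in $\Z^{\cW_{i+1}}$. So each $Q_i$ is a poly-$\Z$ group.

\begin{lem}\label{residual}
We have $\bigcap_i\iota^{-1}(A_i)=\{1\}$. In particular, $\iota$ is injective.
\end{lem}

\begin{proof}
By Lemma \ref{word}, it suffices to show that a nonempty separated word cannot lie in every $A_i$. Suppose that one does. It spells a closed path $\omega_i$ from the base vertex of each $W_i$. Call two positions in the word \emph{$i$-equivalent} if the corresponding edges of $\omega_i$ lie in the same wall. Then $(i+1)$-equivalence implies $i$-equivalence. We show that it is strictly finer for every $i$, which is impossible for a finite word.

Since the word lies in $A_{i+1}$, every $i$-equivalence class has even cardinality. So there are $i$-equivalent positions $r<s$; choose them with $s-r$ minimal, and let $a$ be their label. Some position $t$ between them has a label $b$ which is neither equal nor adjacent to $a$. Let $w\in\cW_i$ be the wall at position $t$. By minimality, no other position in $[r,s]$ lies in $w$.

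Suppose that $r$ and $s$ are $(i+1)$-equivalent. Then the part of $\omega_{i+1}$ strictly between these positions can be closed up, in $W_{i+1}$, by edges whose labels are equal or adjacent to $a$. None of these edges has label $b$. So the image in $W_i$ of the resulting closed path has exactly one edge in $w$. But by the definition of $A_{i+1}$, the image of a closed path of $W_{i+1}$ has an even number of edges in each wall. This is a contradiction.
\end{proof}

From now on we regard $\Gamma$ as a subgroup of $A$.

\subsection{Monomial representations.} \label{monomial}
Introduce a variable $x_w$ for each $w\in\cW_i$. For a generator $a$, define a square matrix $\rho_i(a)$ indexed by the vertices of $W_i$, as follows. If the edge with label $a$ starting at $u$ ends at $u'$ and lies in the wall $w$, then the $(u,u')$ entry is $x_w$. All other entries are zero.

Opposite sides of a square carry the same variable, so the matrices of adjacent generators commute. We obtain a representation $\rho_i$ of $A$ over $\Z[x_w^{\pm1}]=\Z[\Z^{\cW_i}]$. It is the representation induced from the character $\psi_i$ of $A_i$. Note that \emph{the nonzero entries of $\rho_i(a)$ are variables attached to walls with label $a$.}

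\section{Generic vanishing modulo $p$} \label{generic}

Fix a prime $p$. We first state the two results that we quote.

\subsection{}
A group $\pi$ is \emph{RFRS} \cite{Agol} if it has a chain $\pi=\pi^0\geqslant\pi^1\geqslant\cdots$ of finite index normal subgroups, with trivial intersection, such that $\pi^{i+1}$ contains the kernel of $\pi^i\to H_1(\pi^i,\Q)$. Every subgroup $\pi$ of $\Gamma$ is RFRS: take $\pi^i=\pi\cap A_i$, and use \eqref{chain} and Lemma \ref{residual}.

If $\pi$ is residually poly-$\Z$, in particular if it is a subgroup of $\Gamma$, then $\Fp[\pi]$ has a Hughes-free division ring of fractions $\cD_\pi$, unique up to isomorphism \cite[Corollary 1.3]{JZ}. If $\pi$ is itself poly-$\Z$, then $\Fp[\pi]$ is an Ore domain and $\cD_\pi$ is its ordinary division ring of fractions. We need nothing more about $\cD_\pi$ than the next two statements.

\begin{thm}[{Jaikin-Zapirain \cite[Theorem 1.2]{JZ}}]\label{jaikin}
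Let $\pi$ be a group with a decreasing sequence of normal subgroups $J_i$, such that $\bigcap_iJ_i=\{1\}$ and each $\pi/J_i$ is poly-$\Z$. For every matrix over $\Fp[\pi]$, the rank over $\cD_{\pi/J_i}$ converges to the rank over $\cD_\pi$.
\end{thm}

These ranks are integers, so they are in fact equal for large $i$.

\begin{thm}[{Chen \cite[Theorem 1.1]{Chen}}]\label{chen}
Let $\pi$ be the fundamental group of a closed hyperbolic manifold of dimension $e$, and suppose that $\pi$ is RFRS. Then $H_j(\pi,\cD_\pi)=0$ whenever $2j\neq e$.
\end{thm}

\noindent
{\em Remark.} For a given commensurability class and all but finitely many $p$, Theorem \ref{chen} follows from the classical vanishing of $L^2$-harmonic forms; see the introduction of \cite{Chen}. For the remaining primes, Chen combines a proportionality principle with a theorem of Goel on the linear independence of Dirichlet $L$-values. Both works are recent preprints. Our proof that $E_k$ is $p$-integral uses Theorem \ref{chen} only for that prime $p$.

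\medskip

Write $\Fp(x)$ for the field of rational functions in the $x_w$ $(w\in\cW_i)$, and $U_i$ for the representation $\rho_i$ taken over this field.

\begin{prop}\label{vanishing}
Let $L$ be an integral $\Gamma$-module. For all sufficiently large $i$,
$$H_j(Y,L\otimes U_i)=0\qquad\text{for }Y\in\{X\}\cup\cS\text{ and }2j<\dim Y .$$
\end{prop}

\begin{proof}
There are finitely many $Y$, so we may fix one. It is a closed hyperbolic manifold, and $\pi_1Y$ injects into $\Gamma$. Let $\pi$ be the kernel of the action of $\pi_1Y$ on the finite group $L/pL$. Then $\pi$ is RFRS, and is the fundamental group of a finite cover $Y'$ of $Y$. Throughout the proof, $j$ ranges over the degrees with $2j<\dim Y$.

By Theorem \ref{chen}, $H_j(\pi,\cD_\pi)=0$. The subgroups $J_i=\pi\cap K_i$ have trivial intersection, and $\pi/J_i\subset Q_i$ is poly-$\Z$. Apply Theorem \ref{jaikin} to the finitely many boundary matrices of a triangulation of $Y'$. We find that $H_j(\pi,\cD_{\pi/J_i})=0$ for large $i$. Extending scalars to the larger division ring $\cD_{Q_i}$ gives
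$$H_j(\pi,\cD_{Q_i})=0 .$$

The group $\Psi=A_i/K_i$ is free abelian, and is normal of finite index in $Q_i$. Let $\Fp(\Psi)$ be the fraction field of its group algebra. The localization $\Fp[Q_i]\otimes_{\Fp[\Psi]}\Fp(\Psi)$ is a domain of finite dimension over $\Fp(\Psi)$. So it is a division ring, and it equals $\cD_{Q_i}$. In other words, $\cD_{Q_i}$ is the representation of $A$ induced from the tautological character $A_i\to\Fp(\Psi)^\times$. Extending scalars along the inclusion $\Fp(\Psi)\subset\Fp(x)$ given by $\psi_i$, we obtain $U_i$. Hence $H_j(\pi,U_i)=0$.

As a $\pi$-module, $L\otimes U_i$ is a sum of copies of $U_i$. So $H_j(\pi,L\otimes U_i)=0$ in all the degrees under consideration. By the Hochschild--Serre spectral sequence, the same is true with $\pi_1Y$ in place of $\pi$.
\end{proof}

\section{Deforming the trivial representation} \label{deform}

The only relations of $A$ are commutation relations, and these survive when scalars are added to the matrices of a representation. So any representation of $A$ can be joined to the trivial one in an irreducible family. We apply this to $\rho_i$.

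\subsection{} \label{family}
Fix $p$ and $L$, and choose $i$ as in Proposition \ref{vanishing}. Put $m=[A:A_i]$. Introduce a new variable $y_\Sigma$ for each $\Sigma\in\cS$, and set
$$T_\Sigma=y_\Sigma\cdot\mathrm{Id}+\rho_i(a_\Sigma).$$
Say that a variable \emph{belongs to} $\Sigma$ if it is $y_\Sigma$, or if it is $x_w$ for a wall $w$ with label $a_\Sigma$. Each variable belongs to exactly one $\Sigma$, and the entries of $T_\Sigma$ are polynomials in the variables that belong to $\Sigma$.

Let $R$ be obtained from the polynomial ring $\Z_{(p)}[x,y]$ by inverting all the $\det T_\Sigma$. It is a Noetherian unique factorization domain. The rule $a_\Sigma\mapsto T_\Sigma$ defines a representation
$$\sigma:A\longrightarrow\GL_m(R).$$
We shall use two specializations, under each of which the $\det T_\Sigma$ become units:
\begin{itemize}
\item[--] The map $\epsilon:R\to\Z_{(p)}$, given by $x_w\mapsto0$ and $y_\Sigma\mapsto1$, turns $\sigma$ into the trivial representation of rank $m$.
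\item[--] The map $\eta:R\to\Fp(x)$, given by $x_w\mapsto x_w$ and $y_\Sigma\mapsto0$, turns $\sigma$ into $U_i$.
\end{itemize}

\begin{prop}\label{pseudonull}
For $2j<d-1$, the $R$-module $H_j(X,L\otimes\sigma)$ is pseudo-null.
\end{prop}

\begin{proof}
We omit the coefficients $L\otimes\sigma$ from the notation. A bounded complex of finite free modules over a local ring is exact in a given degree as soon as it is so over the residue field. Apply this to the localization of $R$ at $\ker\eta$. By Proposition \ref{vanishing},
\begin{equation}\label{local}
H_j(Y)_{\ker\eta}=0\qquad\text{for }Y\in\{X\}\cup\cS\text{ and }2j<d-1 .
\end{equation}
The prime $\ker\eta$ contains the primes $(0)$ and $(p)$. So the modules $H_j(Y)$ in \eqref{local} are torsion, and their localizations at $(p)$ vanish.

Let $\fq\neq(p)$ be a prime of height one. It is generated by an irreducible nonconstant polynomial $f\in\Z_{(p)}[x,y]$. Choose $\Sigma$ such that $f$ involves a variable belonging to $\Sigma$. Let $\Phi$ be the field of rational functions over $\Q$ in the variables that do \emph{not} belong to $\Sigma$. No nonzero polynomial in those variables is divisible by $f$. Therefore
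$$\Phi\subset R_\fq .$$

Let $Z$ be $\Sigma$ or a component of $X-\Sigma$. The matrices $T_{\Sigma'}$ with $\Sigma'\neq\Sigma$ have entries in $\Phi$. So, by \eqref{omit}, the restriction to $Z$ of the local system $(L\otimes\sigma)_\fq$ is obtained by extension of scalars from a local system of $\Phi$-vector spaces. It follows that, for every $j$,
$$H_j(\Sigma)_\fq\ \text{ and }\ H_j(X-\Sigma)_\fq\ \text{ are free }R_\fq\text{-modules}.$$

Now let $2j<d-1$. The modules $H_j(\Sigma)_\fq$ and $H_{j-1}(\Sigma)_\fq$ are both free and torsion, so they vanish. Cover $X$ by $X-\Sigma$ and a collar of $\Sigma$. The Mayer--Vietoris sequence
$$H_j(\Sigma)^{\oplus2}\to H_j(\Sigma)\oplus H_j(X-\Sigma)\to H_j(X)\to H_{j-1}(\Sigma)^{\oplus2}$$
shows that $H_j(X)_\fq\cong H_j(X-\Sigma)_\fq$. The left side is torsion and the right side is free. So both are zero.
\end{proof}

\subsection{Proof of Theorem \ref{divisibility}.} \label{proofs}
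We prove (1). By Shapiro's lemma we may replace $L$ by an induced module, and suppose that $\Gamma=\Gamma(\fa)$ as in \S \ref{iota}. Fix a prime $p$, and let $R$, $\sigma$ and $m$ be as in \S \ref{family}. Let $C$ be the chain complex of a triangulation of $X$ with coefficients in $L\otimes\sigma$.

If $j<k$ then $2j\leq d-2$, so $H_j(C)$ is pseudo-null by Proposition \ref{pseudonull}. The specialization of $C$ by $\epsilon$ has homology $(H_j(\Gamma,L)\otimes\Z_{(p)})^{\oplus m}$, which has finite length for $j\leq k$. Proposition \ref{integrality} gives
$$m\cdot v_p\big(E_k(\Gamma,L)\big)\geq0 .$$
The integer $m$ depends on $p$ and $L$, but it is positive. As $p$ was arbitrary, $E_k(\Gamma,L)$ is an integer.

We turn to (2). The manifold $\Gamma\backslash\Hy^d$ is closed and oriented. By Poincar\'e duality and the universal coefficient theorem, $L^*$ also has finite homology, and
$$|H_j(\Gamma,L)|=|H^{2n+1-j}(\Gamma,L)|=|H_{2n-j}(\Gamma,L^*)| .$$
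In the alternating product of \eqref{multiple}, the degrees $j<n$ thus contribute $E_{n-1}(\Gamma,L)^{-1}$, and the degrees $j>n$ contribute $E_{n-1}(\Gamma,L^*)^{-1}$. This proves \eqref{multiple}. The two factors $E_{n-1}$ are positive integers by (1). \qed

\subsection{Proof of Theorem \ref{main}.}
Since $M$ is strongly acyclic, the groups $H_j(\Gamma_N,M)$ are finite. By Theorem \ref{divisibility}, for every $N$,
$$\log|H_n(\Gamma_N,M)|\ \geq\ \sum_j(-1)^{j-n}\log|H_j(\Gamma_N,M)| .$$
Divide by $[\Gamma:\Gamma_N]$ and apply \eqref{limit}. For the last assertion, the groups $\Gamma\cap\Gamma(\fa_N)$ are deep for large $N$, and their injectivity radius tends to infinity by Lemma \ref{separation}. \qed

\section{Questions} \label{questions}

\subsection{The upper bound.}
In the setting of Theorem \ref{main}, the formulas \eqref{limit} and \eqref{multiple} give
$$\frac{\log|H_n(\Gamma_N,M)|}{[\Gamma:\Gamma_N]}=c_{G,M}\,\vol(\Gamma\backslash\Hy^d)+\frac{\log\big(E_{n-1}(\Gamma_N,M)\,E_{n-1}(\Gamma_N,M^*)\big)}{[\Gamma:\Gamma_N]}+o(1).$$
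So the limit conjectured in degree $n$ holds if and only if these two integers grow subexponentially.

\medskip
{\em Question. Is $\log E_{n-1}(\Gamma_N,M)=o([\Gamma:\Gamma_N])$ along principal congruence subgroups?}
\medskip

Our argument compares a congruence local system with a generic one. Homology can only jump up under specialization, and for this reason we obtain an inequality in one direction only. For the other direction, one would have to show that congruence local systems behave almost generically modulo $p$. We do not know how to do this.

\subsection{Other lattices.}
Depth was used only through Lemma \ref{separation}, in order to have many independent hypersurfaces. We do not see how to obtain them for subgroups of type $\Gamma_0(\fa)$. In higher rank the obstacle is more basic: for lattices with property (T) the trivial representation is rigid, and there is nothing to deform.

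\medskip
{\em Question. Let $G$ be any group of fundamental rank one, $M$ a strongly acyclic module, and $(\Gamma_N)$ a tower of congruence subgroups with trivial intersection. Is $\liminf_N\,\log E_{n-1}(\Gamma_N,M)/[\Gamma:\Gamma_N]\geq0$?}
\medskip

A positive answer would give the lower bound in the middle degree in general. It asks for much less than the vanishing of torsion growth in the other degrees.

\end{document}
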